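\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\epsilon}
\newcommand{\dt}{\partial_t}
\newcommand{\Dt}{\frac{d}{dt}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\dav}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fp}{\mathfrak p}
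\newcommand{\fm}{\mathfrak m}
\newcommand{\bA}{\mathbb A}
\newcommand{\bD}{\mathbb D}
\newcommand{\dc}{\Delta_c}

\begin{document}

\title{Optimal Rate in the Diffusion Limit of Finite-Entropy Solutions to the Vlasov-Maxwell-Boltzmann System}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
We consider the two-species Vlasov-Maxwell-Boltzmann system for hard spheres in the diffusive scaling, for solutions which only have finite entropy. As long as the limiting Navier-Stokes-Maxwell-Fourier flow is smooth and slower than light, we prove a stability estimate in relative entropy which is uniform in the Knudsen number $\eps$. For ill-prepared data it gives the convergence rate $\eps|\ln\eps|$, after the acoustic wave and the initial layer are subtracted. Without acoustic waves the rate is $\eps$, which is optimal. As a special case, the same rates hold in the Navier-Stokes-Fourier limit of DiPerna-Lions solutions to the Boltzmann equation.
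\end{abstract}

\tableofcontents

\section{Introduction}

A dilute plasma of two species with opposite charges is described by the Vlasov-Maxwell-Boltzmann (VMB) system. In the incompressible diffusive regime \cite{ASR,YZ} it reads
\begin{equation}\label{VMB0}
\left\{\begin{aligned}
&\dt F^\pm+\frac1\eps v\cdot\nabla_xF^\pm\pm\Big(E_\eps+\frac1\eps v\times B_\eps\Big)\cdot\nabla_vF^\pm=\frac1{\eps^2}Q(F^\pm,F^++F^-),\\
&\dt E_\eps-\nabla\times B_\eps=-j_\eps,\quad \dt B_\eps+\nabla\times E_\eps=0,\quad \nabla\cdot E_\eps=\rho_\eps,\quad\nabla\cdot B_\eps=0,\\
&\rho_\eps=\frac1\eps\int(F^+-F^-)dv,\quad j_\eps=\frac1{\eps^2}\int(F^+-F^-)v\,dv .
\end{aligned}\right.
\end{equation}
Here $x,v\in\R^3$, the speed of light is one, and $Q$ is the hard-sphere collision operator, with kernel $|(v-v_*)\cdot\omega|$.

It is convenient to treat the sign $\sigma=\pm1$ of the charge as a variable. Let $M=(2\pi)^{-3/2}e^{-|v|^2/2}$ and $F^\sigma=\frac12MG(t,x,\sigma,v)$. Set
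$$dm=\tfrac12\sum_\sigma M\,dv,\quad d\mu_*=|(v-v_*)\cdot\omega|\,dm_*d\omega,\quad \av{f}=\int f\,dm,\quad\dav{Z}=\iint Z\,d\mu_*dm .$$
Stars and primes have their usual meaning, and collisions do not change $\sigma,\sigma_*$. Then $\rho_\eps=\eps^{-1}\av{\sigma G}$, $j_\eps=\eps^{-2}\av{\sigma vG}$, and the kinetic equations become
\begin{equation}\label{VMB}
\begin{gathered}
DG=\sigma E_\eps\cdot v\,G+\frac1{\eps^2}\int(G'G'_*-GG_*)d\mu_*,\\
D=\dt+\frac1\eps v\cdot\nabla_x+\sigma\Big(E_\eps+\frac1\eps v\times B_\eps\Big)\cdot\nabla_v .
\end{gathered}
\end{equation}
Write $\dc f=f'+f'_*-f-f_*$. The linearized operator $\cL f=-\int\dc f\,d\mu_*$ is nonnegative on $L^2(dm)$, with null space $N={\rm span}\{1,\sigma,v,|v|^2\}$. Let $\Pi$ be the orthogonal projection on $N$ and $\Pi^\perp=1-\Pi$.

As $\eps\to0$, the fluctuation $g_\eps=(G-1)/\eps$ is expected to approach
\begin{equation}\label{V0}
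V_0=u\cdot v+\theta\,\frac{|v|^2-5}2+\sigma\rho,
\end{equation}
where $(u,\theta,\rho,E,B)$ solves the Navier-Stokes-Maxwell-Fourier (NSMF) system
\begin{equation}\label{NSMF}
\left\{\begin{aligned}
&\dt u+u\cdot\nabla u-\kappa_0\Delta u+\nabla\pi=\rho E+j\times B,\quad\nabla\cdot u=0,\\
&\dt\theta+u\cdot\nabla\theta-\kappa_1\Delta\theta=0,\\
&\dt E-\nabla\times B=-j,\quad\dt B+\nabla\times E=0,\quad\nabla\cdot E=\rho,\quad\nabla\cdot B=0,\\
&j=\rho u+\eta(E+u\times B-\nabla\rho).
\end{aligned}\right.
\end{equation}
With $\mathsf A=v\otimes v-\frac13|v|^2{\rm Id}$ and $\mathsf B=\frac12(|v|^2-5)v$, the coefficients are
$$\kappa_0=\tfrac1{10}\av{\mathsf A:\cL^{-1}\mathsf A},\quad\kappa_1=\tfrac2{15}\av{\mathsf B\cdot\cL^{-1}\mathsf B},\quad\eta=\tfrac13\av{\sigma v\cdot\cL^{-1}(\sigma v)}.$$
(The term $u\times B$ is printed with the opposite sign in \cite{YZ}. The sign above is the one given by Lemma \ref{hilbert}.)

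For classical solutions near equilibrium, which were constructed in \cite{Guo,Strain}, diffusive limits were obtained in \cite{Jang,JL,JLZ}; see \cite{LXZ} for a recent result on one species without cutoff. Yang and Zhong \cite{YZ} proved the first convergence rate for \eqref{VMB0} by spectral analysis. For small data with nine derivatives in $(x,v)$, their rate is $\eps|\ln\eps|^2$ outside the initial layer, and $\eps|\ln\eps|$ for well-prepared data.

The program of Bardos, Golse and Levermore \cite{BGL} asks for such limits under the physical bounds alone, that is, for solutions of finite entropy. For the Boltzmann equation it was completed by Golse and Saint-Raymond \cite{GSR1,GSR2}, after the work \cite{LM}. These proofs use compactness and give no rate. For \eqref{VMB0}, the closest result is due to Ars\'enio and Saint-Raymond \cite{ASR}. They proved convergence to dissipative solutions of \eqref{NSMF}, defined by test flows slower than light. Their theorem concerns a Maxwellian cross-section and well-prepared data, assumes that renormalized solutions exist, and gives no rate. The fluid system itself is not known to have solutions of Leray type, cf.\ \cite{HIS}.

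In this paper we prove the limit for hard spheres and ill-prepared data, with a rate, in the class of finite-entropy solutions. We first describe this class. Put
$$h(G|\bar G)=G\ln\frac G{\bar G}-G+\bar G,\qquad q=\frac1{\eps^2}\big(\sqrt{G'G'_*}-\sqrt{GG_*}\big),$$
$$\cE(t)=\int\Big\{\frac1{\eps^2}\av{h(G|1)}+\frac12|E_\eps|^2+\frac12|B_\eps|^2\Big\}dx,$$
and let $\mathbb T(E,B)=\frac12(|E|^2+|B|^2){\rm Id}-E\otimes E-B\otimes B$.

\begin{defn}\label{def1}
$(G,E_\eps,B_\eps)$ with $G\ge0$ is a \emph{renormalized solution} if the following hold. The equations are understood in distributions, together with their initial data.
\begin{enumerate}
\item[(1)] There is $\fd(t)\ge0$ such that, for a.e.\ $t$,
\begin{equation}\label{ent}
\cE(t)+\fd(t)+\int_0^t\!\!\int\dav{q^2}\,dx\,dt'\le\cE(0)<\infty .
\end{equation}
\item[(2)] The Maxwell equations hold. For each $\beta\in C^1$ with $|\beta'(s)|\le C(1+s)^{-1/2}$, $D\beta(G)$ equals $\beta'(G)$ times the right side of \eqref{VMB}.
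\item[(3)] There are measures $\fp(t),\fm(t)$, zero initially and of total variation at most $\fd(t)$ and $10\,\fd(t)$, such that
\begin{equation}\label{mom}
\dt\Big(\frac1\eps\av{vG}+E_\eps\times B_\eps+\fp\Big)+\nabla\cdot\Big(\frac1{\eps^2}\av{v\otimes v(G-1)}+\mathbb T(E_\eps,B_\eps)+\fm\Big)=0 .
\end{equation}
\end{enumerate}
\end{defn}

This is the notion of \cite{LM,GSR2,ASR}. The usual entropy inequality implies \eqref{ent}, because $(a-b)\ln(a/b)\ge4(\sqrt a-\sqrt b)^2$. For a neutral gas, i.e.\ $F^+=F^-$ and $E_\eps=B_\eps=0$, such solutions exist globally, with $\fp=0$, for all data of finite entropy \cite{DL,Lions,LM}. For a plasma, it is an open problem whether the limits of the standard approximations are renormalized. Our estimates hold for these limits in any case.

\begin{defn}\label{def2}
Fix a smooth $\chi_0:\R_+\to[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Let
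$$J=(1-n^{-2}\Delta_x)^{-2},\qquad c_n=\chi_0\Big(\frac{|v|^2+|v_*|^2}n\Big)\chi_0\Big(\frac{\av{G1_{|v|^2\le2n}}}n\Big).$$
The \emph{truncated system} has $c_nd\mu_*$ in place of $d\mu_*$, the fields $JE_\eps,JB_\eps$ in \eqref{VMB}, and the sources $J\rho_\eps,Jj_\eps$ in the Maxwell equations. A \emph{limit solution} is a weak limit, as $n\to\infty$ with $\eps$ fixed, of strong solutions of the truncated systems whose data $(\sqrt G-1,E_\eps,B_\eps)$ converge in $L^2$ with convergence of $\cE(0)$. A \emph{finite-entropy solution} is a renormalized solution or a limit solution.
\end{defn}

Every datum with $\cE(0)<\infty$ which satisfies the Gauss laws has a global limit solution, by the usual construction recalled in Section \ref{s:trunc}.

We use the following notation. The norm of $L^2(dm)$ is $|\cdot|_m$, and $A\lesssim B$ means $A\le CB$ with $C$ independent of $\eps$ and of the kinetic solution. The letter $\fa$ denotes a nonnegative function of $(t,x)$ which is bounded in $L^\infty(0,T;L^2\cap L^\infty)$ uniformly in $\eps$; it may change from line to line. We write
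$$A=\cO(\varphi(t,x))\quad\text{if}\quad |A|\le C_\delta\,\varphi(t,x)\,e^{\delta(|v|^2+|v_*|^2)}\ \text{ for every }\delta>0,$$
where $v_*$ is omitted if $A$ does not depend on it. Such bounds are stable under products, under primes, and under integration against $d\mu_*$.

Let $\bA V=\Pi(v\cdot\nabla_xV)$ be the acoustic operator on $N$-valued functions. Any initial fluctuation in $L^2$ has an orthogonal decomposition $V_0(0)+W^{in}+k^{in}$, where $\bA V_0(0)=0$, $W^{in}$ is $N$-valued and orthogonal to $\ker\bA$, and $\Pi k^{in}=0$. We make three assumptions, which concern only the limiting objects.
\begin{enumerate}
\item[(A1)] $(u,\theta,\rho,E,B)\in C([0,T];H^{10})$ solves \eqref{NSMF}, and $\sup|u|<1$.
\item[(A2)] $W^{in}\in H^{10}$ and $\|e^{-\tau\bA}W^{in}\|_{W^{2,\infty}}\le C(1+\tau)^{-1}$ for $\tau\ge0$.
\item[(A3)] $k^{in}$, $\nabla_xk^{in}$ and $\nabla_vk^{in}$ are $\cO(\fa)$.
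\end{enumerate}
Assumption (A2) is the decay of the three-dimensional wave equation. It holds for the acoustic part of any Schwartz datum. With the constant $\kappa_2>0$ of Lemma \ref{acoustic}, set
\begin{equation}\label{profile}
W=e^{\kappa_2t\Delta}e^{-t\bA/\eps}W^{in},\qquad k=e^{-t\cL/\eps^2}k^{in},\qquad g=V_0+W+k .
\end{equation}
Writing $[s]=\max(\frac12,\min(s,2))$, we measure the error by
$$\cH_\eps(t)=\int\Big\{\frac1{\eps^2}\av{h(G|[1+\eps g])}+\frac12|E_\eps-E|^2+\frac12|B_\eps-B|^2\Big\}dx .$$
Since $h(G|\bar G)\ge(\sqrt G-\sqrt{\bar G})^2$, we have
$$\Big\|\frac2\eps(\sqrt G-1)-g\Big\|_{L^2(dx\,dm)}+\|(E_\eps-E,B_\eps-B)\|_{L^2}\lesssim\sqrt{\cH_\eps}+\eps .$$

Our two main results are the following.

\begin{thm}\label{thm1}
Assume {\rm(A1)--(A3)}. There are $C,\eps_0>0$ such that, for $\eps<\eps_0$, every finite-entropy solution of \eqref{VMB0} satisfies
$$\operatorname*{ess\,sup}_{0\le t\le T}\cH_\eps(t)\le C\big(\cH_\eps(0)+\eps^2|\ln\eps|^2\big).$$
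If $W^{in}=0$, then
$$\operatorname*{ess\,sup}_{0\le t\le T}\cH_\eps(t)\le C\big(\cH_\eps(0)+\eps^2\big).$$
\end{thm}

\begin{thm}\label{thm2}
Assume {\rm(A1)}, $W^{in}=k^{in}=0$ and $\cH_\eps(0)\le C\eps^2$. Let
$$g_1=\tfrac12V_0^2-\cL^{-1}\big\{\mathsf A:\nabla u+\mathsf B\cdot\nabla\theta-\sigma v\cdot(E+u\times B-\nabla\rho)\big\}.$$
Then for every bounded $\Omega\subset\R^3$, with the distance taken in $L^1((1+|v|^2)dm)$,
\begin{equation}\label{second}
\int_0^T\!\!\int_\Omega{\rm dist}(g_\eps-\eps g_1,N)\,dx\,dt\le C_\Omega\eps^2 .
\end{equation}
In particular, Ohm's law holds with $\|j_\eps-j\|_{L^1((0,T)\times\Omega)}\le C_\Omega\eps$. If $\Pi^\perp g_1\not\equiv0$, for instance if $j\not\equiv0$, then $\operatorname*{ess\,sup}_{[0,T]}\cH_\eps\ge c\eps^2$ for small $\eps$ and some $c>0$.
\end{thm}

\begin{cor}\label{cor}
{\rm(1)} For a neutral gas, with $\rho=0$, $E=B=0$ and $k^{in}$ independent of $\sigma$, both theorems hold for the renormalized solutions with $\fp=0$, without the condition $\sup|u|<1$.

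{\rm(2)} Suppose that {\rm(A1)--(A3)} hold for every $T$ and that $\|(u,\theta,\rho,E,B)(t)\|_{L^2}\to0$ as $t\to\infty$. If $\cH_\eps(0)\to0$, then $\operatorname*{ess\,sup}_{t>0}\cH_\eps(t)\to0$.
\end{cor}

\begin{remark}
The kinetic data may be discontinuous, unbounded, or contain vacuum. Apart from $\sup|u|<1$, nothing is assumed small. To our knowledge, no rate was known for renormalized solutions even in the case of Corollary \ref{cor}(1). Such solutions need not be unique (see \cite{OAI} for the periodic problem), and the estimate holds for each of them.

On the other hand, the constant in Theorem \ref{thm1} depends on $T$, and we say nothing beyond the lifespan of the smooth fluid solution. We do not know whether the condition $\sup|u|<1$ can be removed.
\end{remark}

We now explain the proof. Its framework comes from earlier work. The modulated entropy with a defect measure is that of \cite{LM}. Renormalized versions of it were introduced in \cite{SR,ASR}. The use of the Poynting vector, which is responsible for the condition $\sup|u|<1$, is due to \cite{ASR}. The relaxation estimate \eqref{relax} is a relative form of one in \cite{GSR2}. Three further ingredients are needed.

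First, we renormalize around an approximate kinetic solution $\bar G=e^{\eps\phi}$, replacing $G$ by the tangent expression $2\sqrt{\bar GG}-\bar G$. Then the conservation defects are quadratic in the distance to $\bar G$, and they can be absorbed without any compactness.

Second, the hard-sphere kernel produces velocity weights which the entropy does not control. We recover them from the dissipation by cutting the velocities at a radius which depends on the local size of the error (Lemma \ref{weight}).

Third, the magnetic force couples the error to the acoustic wave with a coefficient $\eps^{-1}(1+t/\eps)^{-1}$. Its time integral is of order $|\ln\eps|$, so Gronwall's lemma would lose a power of $\eps$. A second renormalization, which varies slowly on a logarithmic scale, gains exactly the factor $|\ln\eps|^{-1}$ (Lemma \ref{slow}).

Section \ref{s2} contains the spectral facts that we need. In Section \ref{s3} we construct $\bar G$. Section \ref{s4} contains the entropy estimate and the proofs of the main results.

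\section{Spectral analysis}\label{s2}

\subsection{The collision operator}

On functions which are even in $\sigma$, $\cL$ is the linearized Boltzmann operator. On odd functions it is the linear Boltzmann operator. We recall their classical properties, cf.\ \cite{CIP,YZ}. One has $\cL=\nu-K$, where $\nu_0(1+|v|)\le\nu\le\nu_1(1+|v|)$, $\nabla\nu$ is bounded, and $K$ is compact on $L^2(dm)$. Also $\cL\ge\mu>0$ on $N^\perp$. If $Z$ is invariant under the exchange of the two particles and odd under the exchange of pre- and post-collisional velocities, then
\begin{equation}\label{sym}
\dav{fZ}=-\tfrac14\dav{Z\dc f}.
\end{equation}
In particular, $\av{f\cL g}=\frac14\dav{\dc f\,\dc g}$.

\begin{lem}\label{gap}
If $y\in L^2(dm)$ and $\dc y=Z_1+Z_2$, then
$$|\Pi^\perp y|_m\lesssim\dav{Z_1^2}^{1/2}+\|Z_2\|_{L^2(dm\,dm_*d\omega)} .$$
\end{lem}

\begin{proof}
The operator $\nu^{-1}\cL=1-\nu^{-1}K$ is Fredholm on $L^2(dm)$ with kernel $N$. Hence $|\Pi^\perp y|_m\lesssim|\nu^{-1}\int\dc y\,d\mu_*|_m$. By the Cauchy-Schwarz inequality, $|\nu^{-1}\int Z\,d\mu_*|^2$ is bounded both by $C\int Z^2d\mu_*$ and by $C\int Z^2dm_*d\omega$.
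\end{proof}

\begin{lem}\label{tame}
There is $c>0$ with the following property. If $\Pi f=0$ and $f=\cO(1)$, then $e^{-\tau\cL}f=\cO(e^{-c\tau})$ and $\cL^{-1}f=\cO(1)$. If moreover $\nabla_vf=\cO(1)$, their gradients satisfy the same bounds.
\end{lem}

\begin{proof}
We conjugate by $\sqrt M$ and keep the notation $K$. A bound $\cO(1)$ for $f$ means a bound for $\psi=\sqrt Mf$ in all the norms $\|\psi\|_\vartheta=\sup e^{\vartheta|v|^2}|\psi|$, $0<\vartheta<\frac14$. The kernel of $K$ is a linear combination of
$$|v-v_*|e^{-(|v|^2+|v_*|^2)/4}\quad\text{and}\quad\frac{e^{-(|v-v_*|^2+s^2)/8}}{|v-v_*|},\qquad s=\frac{|v|^2-|v_*|^2}{|v-v_*|}.$$
Grad's estimates (see \cite[Lemma 3]{Guo2} for the weighted form) state that
$$|K\psi|\le C\|\psi\|_{L^2},\qquad|K\psi(v)|\le C_\vartheta(1+|v|)^{-1}e^{-\vartheta|v|^2}\|\psi\|_\vartheta .$$
Using the first for bounded $v$ and the second for large $v$, we get $\|K\psi\|_\vartheta\le\frac{\nu_0}4\|\psi\|_\vartheta+C_\vartheta\|\psi\|_{L^2}$. Insert this and the $L^2$ decay $e^{-\mu\tau}$ into
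$$\psi(\tau)=e^{-\nu\tau}\psi(0)+\int_0^\tau e^{-\nu(\tau-\tau')}K\psi(\tau')d\tau' .$$
This gives the first bound with $c=\frac12\min(\mu,\nu_0)$.

Next, $|\nabla_vs|\lesssim1+|v|/|v-v_*|$ and $\vartheta(|v|^2-|v_*|^2)\le\frac\vartheta2(|v-v_*|^2+s^2)$. Differentiating the kernel therefore gives $|\nabla K\psi|\le C_\vartheta(1+|v|)e^{-\vartheta|v|^2}\|\psi\|_\vartheta$. The gradient bound follows from the same Duhamel formula. Finally, $\cL^{-1}f=\int_0^\infty e^{-\tau\cL}f\,d\tau$.
\end{proof}

\subsection{The acoustic operator}

A direct computation gives
\begin{equation}\label{Aform}
\bA\Big(n_1+u_1\cdot v+\theta_1\frac{|v|^2-3}2+\sigma\rho_1\Big)=\frac{|v|^2}3\nabla\cdot u_1+v\cdot\nabla(n_1+\theta_1).
\end{equation}
Its symbol is $i|\xi|\sum_{l=0,\pm}c_l\Pi_l(\xi/|\xi|)$, where $c_0=0$, $c_\pm=\pm\sqrt{5/3}$, and $\Pi_\pm$ are orthogonal projections of rank one. Let $\bD V=\Pi(v\cdot\nabla\cL^{-1}\Pi^\perp v\cdot\nabla V)$.

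\begin{lem}\label{acoustic}
There is $\kappa_2>0$ such that $\Pi_\pm\bD\Pi_\pm=\kappa_2\Delta\Pi_\pm$. For $W$ as in \eqref{profile}, there is an $N$-valued $W_1$, bounded in $L^\infty_tH^9$ and independent of $\sigma$, such that
$$(\dt+\eps^{-1}\bA)(W+\eps W_1)=\bD W+\eps\kappa_2\Delta W_1 .$$
\end{lem}

\begin{proof}
Let $h_\pm$ be a real unit vector in the range of $\Pi_\pm$, and put $f_\pm=\Pi^\perp(v\cdot\xi\,h_\pm)/|\xi|$. Then $f_\pm\ne0$, and $\kappa_2=\av{f_\pm\cL^{-1}f_\pm}$ does not depend on $\xi$ or on the sign, by the orthogonal invariance of $\cL$. It now suffices to take
$$\hat W_1=\sum_\pm\sum_{l\ne\pm}\frac{\Pi_l\bD(\xi)\Pi_\pm\hat W}{i|\xi|(c_l-c_\pm)} .\qedhere$$
\end{proof}

\section{Fluid approximations}\label{s3}

In this section we construct the approximate solution $\bar G$. For an $N$-valued function $V$, let
\begin{align*}
\Psi[V]&=-\cL^{-1}\Pi^\perp\big\{v\cdot\nabla_xV+\sigma(v\times B)\cdot\nabla_vV-\sigma E\cdot v\big\},\\
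\cN[V]&=v\cdot\nabla_x\Psi[V]+\sigma E\cdot\nabla_vV+\sigma(v\times B)\cdot\nabla_v\Psi[V]-\int V_*\dc\Psi[V]\,d\mu_* .
\end{align*}

\begin{lem}\label{hilbert}
We have $\bA V_0=0$ and $\dt V_0+\Pi\cN[V_0]+\bA V_1=0$, where
$$V_1=\pi-\tfrac12|u|^2-\tfrac54\theta^2-\tfrac12\rho^2+(\kappa_1\nabla\theta-u\theta)\cdot v\ \in C^1([0,T];H^7).$$
\end{lem}

\begin{proof}
The first identity follows from \eqref{Aform}. Put $U=E+u\times B-\nabla\rho$ and $\Psi=\Psi[V_0]$, so that
$$S:=-\cL\Psi=\mathsf A:\nabla u+\mathsf B\cdot\nabla\theta-\sigma v\cdot U .$$
For $\psi\in N$, formula \eqref{sym} gives $\dav{\psi(V_0+V_{0*})\dc\Psi}=0$. Hence
$$\av{\psi\cN[V_0]}=\nabla\cdot\av{v\psi\Psi}+\av{\psi\sigma E\cdot(u+\theta v)}-\av{\sigma\Psi(v\times B)\cdot\nabla_v\psi}+\av{\psi V_0S}.$$
The moments of $\dt V_0+\cN[V_0]$ are therefore as follows:
\begin{align*}
\psi=\sigma:&\quad\dt\rho+\eta\nabla\cdot U+u\cdot E-u\cdot U=\dt\rho+\nabla\cdot j=0,\\
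\psi=\tfrac12(|v|^2-5):&\quad\tfrac52(\dt\theta-\kappa_1\Delta\theta+u\cdot\nabla\theta)=0,\\
\psi=1:&\quad-\dt\theta=-\nabla\cdot(\kappa_1\nabla\theta-u\theta),\\
\psi=v:&\quad\dt u-\kappa_0\Delta u-\eta U\times B+u\cdot\nabla u+\nabla\big(\tfrac12|u|^2+\tfrac54\theta^2\big)-\rho U\\
&\qquad=-\nabla\big(\pi-\tfrac12|u|^2-\tfrac54\theta^2-\tfrac12\rho^2\big).
\end{align*}
By \eqref{Aform}, these are the moments of $-\bA V_1$. Finally, $\pi=\Delta^{-1}\nabla\cdot(\rho E+j\times B-u\cdot\nabla u)$. The expression in parentheses belongs to $C^1_t(L^1\cap H^7)$, and $L^1\cap L^2\subset\dot H^{-1}$. This gives the regularity of $V_1$.
\end{proof}

With $c$ from Lemma \ref{tame}, define
$$\ell(t)=1+\eps^{-1}e^{-ct/\eps^2},\qquad\lambda(t)=(1+t/\eps)^{-1},\qquad\varrho(t)=\eps+\eps^{-1}e^{-ct/\eps^2}+\lambda(t).$$
If $W^{in}=0$, we set $\lambda=0$ instead. Then $\eps\ell\lesssim1$, $\eps\ell^2+\lambda\ell\lesssim\varrho$ and $\int_0^T\ell^2dt\lesssim1$. Moreover,
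\begin{equation}\label{rho}
\bar\varrho:=\int_0^T\varrho\,dt\lesssim\begin{cases}\eps|\ln\eps|&\text{in general},\\ \eps&\text{if }W^{in}=0.\end{cases}
\end{equation}

Let $V=V_0+\eps V_1+W+\eps W_1$ and $\phi^\sharp=V+\eps\Psi[V]+k$. By Lemma \ref{tame}, $\phi^\sharp=\cO(\fa)$. Hence we can choose $R_\eps\le|\ln\eps|$, with $R_\eps^2/|\ln\eps|\to\infty$ slowly enough, so that $|\phi^\sharp-u\cdot v|\le\eps^{-1/10}$ for $|v|\le2R_\eps$ and small $\eps$. Put
$$\chi=\chi_0(|v|/R_\eps),\quad\zeta=\chi(\phi^\sharp-u\cdot v),\quad\zeta_W=\chi\,v\cdot\av{vW},\quad\phi=u\cdot v+\zeta,\quad\bar G=e^{\eps\phi}.$$
Let $\bar D$ be the operator $D$ with $(E,B)$ in place of $(E_\eps,B_\eps)$. Let $\bar\rho=\eps^{-1}\av{\sigma\bar G}$ and $\bar\jmath=\eps^{-2}\av{\sigma v\bar G}$. Define $\cC$ and the residual $r$ by
\begin{equation}\label{res}
\bar G\,\cC=\frac1{\eps^2}\int(\bar G'\bar G'_*-\bar G\bar G_*)d\mu_*,\qquad\bar D\phi=\frac1\eps(\sigma E\cdot v+\cC)+r .
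\end{equation}

\begin{lem}\label{ref}
We have $|\zeta|\le\eps^{-1/10}$ and $\phi=g+\cO(\eps\fa)$. Moreover:
\begin{enumerate}
\item[\rm(1)] $\zeta,\nabla_v\zeta=\cO(\fa)$ and $\eps\bar D\zeta=\cO(\ell\fa)$;
\item[\rm(2)] $\dc\phi=\dc\zeta=\cO(\eps\ell\fa)$ and $v\times\nabla_v(\zeta-\zeta_W)=\cO(\eps\ell\fa)$;
\item[\rm(3)] $|\zeta_W|+\eps|\bar D\zeta_W|\lesssim\lambda|\ln\eps|^2$ and $\zeta_W,\nabla_v\zeta_W=\cO(\fa)$;
\item[\rm(4)] $r=r_1+r_2$, where $\Pi r_1=0$, $r_1=\cO(\fa)$ and $r_2=\cO(\varrho\fa)$;
\item[\rm(5)] $|\bar\rho-\rho|+|\bar\jmath-j|\lesssim\varrho\fa$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $R_\eps^2/|\ln\eps|\to\infty$, both $1-\chi$ and $\nabla\chi$ are $\cO(\eps^a)$ for every $a$. So the cutoff only produces negligible errors. Items (1)--(3) follow from Lemma \ref{tame} and (A2), since $\dc V=0$ and $\chi$ is radial.

We have $\cC=\eps^{-2}\int\bar G_*(e^{\eps\dc\phi}-1)d\mu_*$ and $|\eps\dc\phi|\le1$. Taylor's formula gives
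$$\cC=-\cL\Psi[V]-\eps^{-1}\cL k+\eps\int V_*\dc\Psi[V]\,d\mu_*+\cO\big((\eps^2+e^{-ct/\eps^2})\fa\big).$$
By the definitions of $\Psi$ and $k$,
$$r=\dt V+\eps^{-1}\bA V+\eps\dt\Psi[V]+\cN[V]+\cO(\varrho\fa).$$
Take $r_1=\eps\dt\Psi[V]+\Pi^\perp\cN[V]$. In $\Pi\cN[V]$, the only term which is linear in $W$ and contains no other factor is $-\bD W$. Thus (A2) gives $\Pi\cN[V]=\Pi\cN[V_0]-\bD W+\cO((\eps+\lambda)\fa)$. Now (4) follows from Lemmas \ref{acoustic} and \ref{hilbert}.

Finally, $\bar\rho=\av{\sigma\phi}+O(\eps\fa)$ and $\bar\jmath=\eps^{-1}\av{\sigma v\phi}+\frac12\av{\sigma v\phi^2}+O(\eps\fa)$. Since $\av{\sigma vV}=0$ and $\av{\sigma v(\Psi[V_0]+\frac12V_0^2)}=j$, we obtain (5).
\end{proof}

\section{Diffusion limit}\label{s4}

In Sections \ref{s:w} and \ref{s:e}, $(G,E_\eps,B_\eps)$ is a renormalized solution and $\eps$ is small. Set
$$w=\sqrt G,\quad\bar w=\sqrt{\bar G},\quad y=\frac2\eps(w-\bar w),\quad f=\frac{G-\bar G}\eps=\bar wy+\frac\eps4y^2,$$
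$$e=E_\eps-E,\quad b=B_\eps-B,\quad\cK=D-\bar D=\sigma\Big(e+\frac1\eps v\times b\Big)\cdot\nabla_v .$$
For the collision terms, put
$$a=\bar w\bar w_*,\quad\alpha=\frac\eps2(\bar wy_*+y\bar w_*),\quad\bar q=\frac{a'-a}{\eps^2},\quad p=q-\bar q .$$
Then
\begin{equation}\label{p}
p=\frac{\alpha'-\alpha}{\eps^2}+\frac14(y'y'_*-yy_*),\qquad\bar G\,\cC=\int(2a\bar q+\eps^2\bar q^2)d\mu_* .
\end{equation}
Since $a'=a\exp(\eps\dc\zeta/2)$, Lemma \ref{ref} gives
\begin{equation}\label{qbar}
\bar q=\cO(\ell\fa),\qquad|\bar q|\lesssim\eps^{-11/10}a,\qquad\frac{(a+a')\dc\phi}{4\eps}=\bar q+\cO(\eps^2\ell\fa).
\end{equation}

\subsection{Weighted estimate}\label{s:w}

Let $I=1_{\{G<1/4\}}$ and $\varpi=1+|v|^2+e^{|v|^2/32}I$. We use the following functions of $(t,x)$:
$$\fh=\eps^{-2}\av{h(G|\bar G)},\quad X=|y|_m,\quad Y=\av{\varpi y^2}^{1/2},\quad P=\dav{p^2}^{1/2}.$$
Note that $X^2\le4\fh$.

\begin{lem}\label{weight}
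For a.e.\ $(t,x)$ and all $R\ge8$,
\begin{align}
|\Pi^\perp y|_m&\lesssim\eps(P+X+X^2),\label{relax}\\
\av{\varpi y^21_{|v|\ge R}}&\lesssim\fh+\eps^{-1}e^{-R^2/8}X,\label{tail}\\
Y^2&\lesssim\fh+\eps^{3/2}P^2+\eps X.\label{Y}
\end{align}
The proof of \eqref{tail} uses only $\frac12e^{-|v|}\le\bar G\le2e^{|v|}$.
\end{lem}

\begin{proof}
By \eqref{p}, $\dc y=2\eps p-(Z'-Z)$, where $Z=(\bar w-1)y_*+y(\bar w_*-1)+\frac\eps2yy_*$. Since $|\bar w-1|_m\lesssim\eps$, Lemma \ref{gap} gives \eqref{relax}.

Let $|v|\ge8$. Where $G\ge\bar Ge^{|v|^2/8}$, we have $I=0$ and $|v|^2y^2\le4\eps^{-2}|v|^2G\lesssim\eps^{-2}h(G|\bar G)$. Elsewhere $|y|\lesssim\eps^{-1}e^{|v|^2/12}$. So the latter set contributes at most
$$C\eps^{-1}X\,\big|e^{|v|^2/32+|v|^2/12}1_{|v|\ge R}\big|_m\lesssim\eps^{-1}e^{-R^2/8}X .$$
This proves \eqref{tail}.

Now let $s=\min(1,\eps X+\eps^2)$, and choose $R$ by $e^{-R^2/8}=e^{-8}s$. Then \eqref{tail} is bounded by $C(\fh+\eps X)$. On $|v|\le R$ we split $y=\Pi y+\Pi^\perp y$ and get
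$$\av{\varpi y^21_{|v|\le R}}\lesssim X^2+s^{-1/4}|\Pi^\perp y|_m^2 .$$
If $s=1$, this is at most $CX^2$. If $s<1$, then by \eqref{relax} the last term is at most $C\eps^{3/2}(P^2+X^2)+Cs^{7/4}X^2$. This proves \eqref{Y}.
\end{proof}

\subsection{Entropy estimate}\label{s:e}

Put
$$\gamma(t)=\ell+\frac{\lambda^2}\eps+\frac\lambda{\eps|\ln\eps|},\qquad\text{so that}\quad\int_0^T\gamma\,dt\lesssim1 .$$
We call a function of $(t,x)$ \emph{admissible} if it is bounded by a constant times
\begin{equation}\label{adm}
\begin{aligned}
&\gamma(X^2+|e|^2+|b|^2)+\sqrt\gamma(X+|b|)P+\fa(\ell Y^2+PY+\eps\ell P)\\
&\qquad+\varrho\fa(X+|e|+|b|)+\eps^{1/2}P^2+\eps^2\ell^2\fa^2 .
\end{aligned}
\end{equation}
The sign $\simeq$ means equality up to an admissible function. Between functions of $t$ alone, it means equality up to the $x$-integral of an admissible function and a term $O(\fd(t))$. We repeatedly use the bounds
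$$\dav{|\cO(1)y|}\lesssim X,\qquad\dav{|\cO(1)yy_*|}\lesssim X^2,\qquad\dav{|\cO(1)p|}\lesssim P,$$
and their starred and primed versions.

Let $\beta(s)=2\sqrt s$ for $s\ge\frac14$ and $\beta(s)=2s+\frac12$ for $s\le\frac14$. Define
$$z=\frac1\eps\big(\bar w\beta(G)-2\bar G\big).$$
We only use $z$ for $|v|\le2R_\eps$. There $\frac34\le\bar w\le\frac54$, and hence
\begin{equation}\label{z}
I\lesssim\eps|y|I,\quad|z-\bar wy|\lesssim\eps y^2I,\quad|z|\lesssim|y|,\quad|w\beta'(G)-1|\le I,\quad|\bar w\beta'(G)-1|\lesssim\min(1,\eps|y|).
\end{equation}
We have $\eps^{-2}(G'G'_*-GG_*)=2ww_*q+\eps^2q^2$. By \eqref{res}, $D\bar w=\frac12\bar w(\sigma E\cdot v+\cC+\eps r+\eps\cK\phi)$. Thus the renormalized equation gives
\begin{equation}\label{zeq}
\eps(Dz-\sigma E_\eps\cdot v\,z)=\cS+\Big(\bar G-\frac{\eps z}2\Big)(\sigma e\cdot v-\eps\cK\phi-\eps r)+\sigma E_\eps\cdot v\,\bar w\Big(G\beta'-\frac\beta2\Big),
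\end{equation}
where $|G\beta'-\beta/2|\le I$ and
$$\cS=\int\bar w\beta'(G)\big(2ww_*q+\eps^2q^2\big)d\mu_*+\Big(\frac{\eps z}2-\bar G\Big)\cC .$$

\begin{lem}\label{coll}
We have
$$\frac1\eps\av{\phi\bar G\cC}\simeq-\dav{\bar q^2},\qquad\frac1\eps\av{\bar wy\,\cC}\simeq-\dav{\bar qp},\qquad\frac1\eps\av{\zeta\cS}\simeq-\dav{\bar qp}.$$
\end{lem}

\begin{proof}
Since $\bar G\cC=\int(a+a')\bar q\,d\mu_*$, the first relation follows from \eqref{sym} and \eqref{qbar}. For the second, we use \eqref{p} and the symmetries of $\bar q$:
$$\frac1\eps\av{\bar wy\,\cC}=\frac2\eps\dav{y\bar w_*\bar q}+O(\eps\ell^2\fa X)\simeq-\frac1{\eps^2}\dav{(\alpha'-\alpha)\bar q}=-\dav{\bar qp}+O(\ell\fa X^2).$$

For the third, \eqref{p} gives $\cS=\int\{2(ap+\alpha\bar q)+T_1+T_2+T_3\}d\mu_*$, where
\begin{align*}
T_1&=\eps\bar wy_*p+2\bar w(w\beta'-1)w_*q,\qquad T_2=\eps^2(\bar w\beta'q^2-\bar q^2),\\
T_3&=\eps\Big(\frac z{\bar w}-y\Big)\bar w_*\bar q+\frac{\eps^3z\bar q^2}{2\bar G}.
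\end{align*}
Insert $w_*=\bar w_*+\eps y_*/2$ and $q=\bar q+p$. By \eqref{z},
$$\frac1\eps\sum_i|T_i|\lesssim(|y_*|+I|y|\bar w_*)|p|+\eps(Iy^2\bar w_*+|yy_*|)|\bar q|+\eps(p^2+|p\bar q|)+\eps^2\bar q^2|y| .$$
The collision kernel is at most $(1+|v|)(1+|v_*|)$, and $\zeta=\cO(\fa)$ does not depend on $v_*$. Using also $|\zeta|\le\eps^{-1/10}$, we get
$$\frac1\eps\sum_i\dav{|\zeta T_i|}\lesssim\fa\big(PY+\eps\ell Y^2+\eps\ell P+\eps^2\ell^2X\big)+\eps^{9/10}P^2,$$
which is admissible. For the main term, write
$$2(ap+\alpha\bar q)=(a+a')p+(\alpha+\alpha')\bar q-\bar q(\eps^2p+\alpha'-\alpha).$$
By \eqref{p}, the last term contributes $O(\eps\ell\fa(P+X^2))$. Formula \eqref{sym} applies to the first two terms. By \eqref{qbar}, they contribute
$$-\frac1{4\eps}\dav{\dc\phi\,\{(a+a')p+(\alpha+\alpha')\bar q\}}=-\dav{\bar qp}+O(\eps^2\ell\fa P+\eps\ell^2\fa X).\qedhere$$
\end{proof}

Let $\bar\cE$ be the functional $\cE$ evaluated at $(\bar G,E,B)$, and define
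$$\mathcal F(t)=\bar\cE+\int\big\{\av{\zeta z}+u\cdot(\av{vf}+e\times b)+E\cdot e+B\cdot b\big\}dx+\int u\cdot d\fp .$$
By \eqref{ent} and \eqref{tail}, all velocity averages below belong to $L^1_t(L^1_x+L^2_x)$. So test functions in $L^2_x\cap L^\infty_x$ are allowed, by a cutoff in $x$. Identities for time derivatives are meant in integrated form, between $0$ and a.e.\ $t$.

\begin{lem}\label{lin}
We have $\displaystyle\Dt\mathcal F\simeq\int\big\{\av{z\cK\zeta_W}-\dav{\bar q^2+2\bar qp}\big\}dx$.
\end{lem}

\begin{proof}
We first test \eqref{zeq} with $\zeta/\eps$. An integration by parts in $v$ gives $\av{\zeta\bar G(\sigma e\cdot v-\eps\cK\phi)}=\av{\bar G\cK\zeta}$. In the second term on the right of \eqref{zeq}, the part containing $z$ contributes $O(\fa X(|e|+|b|+\eps\ell))$. The last term contributes $O(\fa X|e|+\eps\fa Y^2)$. By Lemma \ref{ref}(2), $\av{z\cK(\zeta-\zeta_W)}$ is admissible. By \eqref{z}, $\av{(z-\bar wy)\bar D\zeta}=O(\ell\fa Y^2)$. With Lemma \ref{coll}, we obtain
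\begin{equation}\label{i1}
\Dt\int\av{\zeta z}dx\simeq\int\Big\{\av{\bar wy\bar D\zeta}+\frac1\eps\av{\bar G\cK\zeta}-\av{\zeta\bar Gr}-\dav{\bar qp}+\av{z\cK\zeta_W}\Big\}dx .
\end{equation}

Next we use the momentum law. By \eqref{res},
$$\eps^{-1}\dt\av{v\bar G}+\eps^{-2}\nabla\cdot\av{v\otimes v\bar G}=\bar\rho E+\bar\jmath\times B+\av{v\bar Gr}.$$
Each term of $E_\eps\times B_\eps-e\times b$ contains a smooth factor. So the two Maxwell systems give
$$\dt(E_\eps\times B_\eps-e\times b)+\nabla\cdot\big(\mathbb T(E_\eps,B_\eps)-\mathbb T(e,b)\big)=-(\rho_\eps E+j_\eps\times B+\rho e+j\times b).$$
Subtracting both identities from \eqref{mom}, we find
\begin{multline}\label{relmom}
\dt(\av{vf}+e\times b+\fp)+\nabla\cdot\big(\eps^{-1}\av{v\otimes vf}+\mathbb T(e,b)+\fm\big)\\
=(\rho_\eps-\bar\rho)E+(j_\eps-\bar\jmath)\times B+\rho e+j\times b-\av{v\bar Gr}.
\end{multline}
We test this with $u$. The terms containing $f$ add up to $\av{f\bar D(u\cdot v)}=\av{\bar wy\bar D(u\cdot v)}+O(\fa Y^2)$. Also $u\cdot(\bar\rho e+\bar\jmath\times b)=\eps^{-1}\av{\bar G\cK(u\cdot v)}$. We use Lemma \ref{ref}(5) and add \eqref{i1}. The result is
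\begin{multline}\label{i2}
\Dt\Big[\mathcal F-\bar\cE-\int(E\cdot e+B\cdot b)dx\Big]\\
\simeq\int\Big\{\av{\bar wy\bar D\phi}+\frac1\eps\av{\bar G\cK\phi}-\av{\phi\bar Gr}-\dav{\bar qp}+\av{z\cK\zeta_W}\Big\}dx .
\end{multline}
Here $\eps^{-1}\av{\bar G\cK\phi}=\eps^{-2}\av{\cK\bar G}=e\cdot\bar\jmath$. By \eqref{relax} and Lemma \ref{ref}(4),
$$|\av{\bar wyr}|\lesssim\eps\fa(P+X+X^2)+\varrho\fa X,$$
which is admissible. Moreover $\eps^{-1}\av{\sigma v\bar wy}=j_\eps-\bar\jmath+O(Y^2)$. Hence \eqref{res} and Lemma \ref{coll} give
$$\av{\bar wy\bar D\phi}\simeq E\cdot(j_\eps-\bar\jmath)-\dav{\bar qp}.$$

Finally, \eqref{res}, Lemma \ref{coll} and the Maxwell equations give
\begin{gather*}
\Dt\bar\cE\simeq\int\big\{\av{\phi\bar Gr}-\dav{\bar q^2}+E\cdot(\bar\jmath-j)\big\}dx,\\
\Dt\int(E\cdot e+B\cdot b)dx=-\int\big\{E\cdot(j_\eps-j)+e\cdot j\big\}dx .
\end{gather*}
We add these to \eqref{i2}. The terms $\av{\phi\bar Gr}$ cancel, and the currents leave only the admissible term $e\cdot(\bar\jmath-j)$.
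\end{proof}

The remaining term $\av{z\cK\zeta_W}$ has size $\eps^{-1}\lambda X|b|$, which is too large by a factor $|\ln\eps|$. Let $\Xi:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,\frac35]$ and to $0$ on $[\frac45,\infty)$. Define
$$\Theta(s)=s\,\Xi\Big(\frac{\ln|s|}{|\ln\eps|}\Big),\qquad\Gamma(s)=s-\Theta(s).$$

\begin{lem}\label{slow}
We have $|\av{\zeta_W\Gamma(z)}|\lesssim\eps^{1/2}X^2$ and
$$\Dt\int\av{\zeta_W\Gamma(z)}dx\simeq\int\av{z\cK\zeta_W}dx .$$
\end{lem}

\begin{proof}
Let $I_1=1_{\{|z|\ge\eps^{-3/5}\}}$. Then
\begin{equation}\label{I1}
|\Gamma'(z)|\lesssim I_1,\qquad|\Gamma(z)|\le|z|I_1,\qquad I_1\lesssim\min(\eps^{3/5}|y|,\eps^{6/5}y^2).
\end{equation}
The first assertion follows. Now $\Theta(z)$ is a $C^1$ function of $(\bar w,G)$ which vanishes for large $G$. It is a $C^1$ limit of finite sums of products of a function of $\bar w$ and a function of $G$ with bounded support. So Definition \ref{def1}(2) gives $D\Gamma(z)=\Gamma'(z)Dz$, and
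$$\Dt\int\av{\zeta_W\Gamma(z)}dx=\int\big\{\av{\Gamma(z)\cK\zeta_W}+\av{\Gamma(z)\bar D\zeta_W}+\av{\zeta_W(\Gamma'(z)Dz-\sigma E_\eps\cdot v\,\Gamma(z))}\big\}dx .$$

\emph{Step 1. The last two terms are admissible.} We use \eqref{zeq}, \eqref{I1}, Lemma \ref{ref}(3) and $|v|\le2|\ln\eps|$. Let $L_\eps=|\ln\eps|^4$. First, $|\av{\Gamma(z)\bar D\zeta_W}|\lesssim L_\eps\lambda\eps^{-2/5}X^2$. Since $I_1(\eps^{-1}+|z|)\lesssim\eps^{-2/5}|y|$, the terms which do not involve $\cS$ contribute at most
$$CL_\eps\lambda\big\{\eps^{-2/5}X(|e|+|b|+\eps\ell\fa)+X^2\big\}.$$
For $\cS$, we use the crude bound
$$|\cS|\lesssim\int\big\{(\bar w_*+\eps|y_*|)(|p|+|\bar q|)+\eps^2(p^2+\bar q^2)\big\}d\mu_*+(1+\eps|z|)|\cC| .$$
By \eqref{qbar}, $|\bar q|\lesssim\eps^{-11/10}\bar w_*$ and $|\cC|\lesssim\eps^{-11/10}(1+|v|)$ on the support of $\zeta_W$. Hence
$$\eps^{-1}\av{|\zeta_WI_1\cS|}\lesssim L_\eps\lambda\big(\eps^{-2/5}XP+\eps^{-9/10}X^2+\eps P^2\big)+\fa PY .$$
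All these terms are admissible.

\emph{Step 2. The term $\av{\Theta(z)\cK\zeta_W}$ is admissible.} Its electric part is $O(X|e|)$. Since $\chi$ is radial, its magnetic part is at most $C\eps^{-1}\lambda|b|\,|\av{\sigma v\chi\Theta(z)}|$. We may assume $X>0$. Let $\Xi_0=\Xi(\ln X/|\ln\eps|)$, which does not depend on $(\sigma,v)$. Since $\Xi$ is Lipschitz,
$$|\Theta(z)-\Xi_0z|\lesssim\frac{|z|}{|\ln\eps|}\Big|\ln\frac{|z|}X\Big|\lesssim\frac X{|\ln\eps|}\Big(1+\frac{|z|^{3/2}}{X^{3/2}}\Big).$$
By H\"older's inequality, $\av{|v|\chi|\Theta(z)-\Xi_0z|}\lesssim X/|\ln\eps|$. If $\Xi_0\ne0$, then $X\le\eps^{-4/5}$. In this case we use $\sigma v\perp N$, \eqref{relax} and \eqref{z}:
$$|\av{\sigma v\chi z}|\lesssim|\av{\sigma vy}|+\eps X+\eps|\ln\eps|X^2\lesssim\eps P+\eps^{1/5}|\ln\eps|X .$$
So the magnetic part is at most $C\lambda|b|\big(P+\frac X{\eps|\ln\eps|}\big)$, which is admissible. Since $\Gamma(z)=z-\Theta(z)$, the lemma follows.
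\end{proof}

We can now close the estimate. Let $\cM(t)=\int(\fh+\frac12|e|^2+\frac12|b|^2)dx+\fd(t)$, with $\fd(0)=0$.

\begin{lem}\label{stab}
We have $\displaystyle\operatorname*{ess\,sup}_{[0,T]}\cM+\int_0^T\!\!\int P^2dx\,dt\lesssim\cM(0)+\bar\varrho^2$.
\end{lem}

\begin{proof}
Let $\Lambda=\cE+\fd-\mathcal F+\int\av{\zeta_W\Gamma(z)}dx$. Since $\fh=\eps^{-2}\av{h(G|1)-h(\bar G|1)}-\av{\phi f}$,
$$\Lambda=\cM+\int\av{\zeta(f-z)+\zeta_W\Gamma(z)}dx-\int u\cdot(e\times b)\,dx-\int u\cdot d\fp .$$
The first integrand is $O(\eps^{1/2}X^2)$. As $\sup|u|<1$, it follows that $\cM\lesssim\Lambda\lesssim\cM$.

We have $q^2-\bar q^2-2\bar qp=p^2$. By \eqref{ent} and Lemmas \ref{lin} and \ref{slow}, $\Lambda(t)-\Lambda(0)+\int_0^t\!\int P^2$ is bounded by $C\int_0^t\fd$ plus a constant times the integral of \eqref{adm}. By \eqref{Y},
$$\ell\fa Y^2\lesssim\ell\fh+\eps^{1/2}P^2+\varrho\fa X .$$
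Young's inequality absorbs all terms containing $P$, and we obtain
$$\cM(t)+\int_0^t\!\!\int P^2\lesssim\cM(0)+\eps^2+\int_0^t\big(\gamma\cM+\varrho\sqrt{\cM}\big)dt' .$$
Finally, $\varrho\sqrt{\cM}\le\varrho\bar\varrho+(\varrho/\bar\varrho)\cM$ and $\eps\lesssim\bar\varrho$. Gronwall's lemma concludes the proof.
\end{proof}

\subsection{The truncated systems}\label{s:trunc}

The truncated collision operator acts on a bounded set of velocities, where it is bounded by $C_n\sup G$. The force fields are bounded in $W^{2,\infty}$ by $C_n\sqrt{\cE}$. So, for data with $G>0$ and $G-1\in C_c^\infty$, the usual fixed point argument along characteristics (cf.\ \cite{DL,Lions}) gives a global, locally Lipschitz solution. It satisfies the conservation laws and the entropy identity. General data are approximated by mollification and truncation, and the entropy bound gives weakly convergent subsequences. Thus limit solutions exist.

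For these systems we set $q=\sqrt{c_n}\,q_0$, where $q_0=\eps^{-2}(w'w'_*-ww_*)$, and still $p=q-\bar q$. Then \eqref{ent} holds.

\begin{lem}\label{trunc}
For $n\ge\eps^{-6}$, Lemmas \ref{weight} and \ref{stab} hold for the truncated system, uniformly in $n$, with the additional term $\eps^3(\fh+X/\eps)^{1/2}$ on the right of \eqref{relax}.
\end{lem}

\begin{proof}
We go through the changes.

\emph{The collision kernel.} The first identity in \eqref{p} now has the error $(\sqrt{c_n}-1)q_0$ on its right side. In $\cS$, the term $2ww_*q$ is multiplied by $\sqrt{c_n}$. The crude bound for $\cS$ in Lemma \ref{slow} is unchanged. In Lemma \ref{coll}, the new errors are bounded by
\begin{equation}\label{err}
\dav{|\cO(\ell\fa)q_0|1_{c_n\ne1}}+\eps^{-1}\dav{|\zeta|w_*|q|1_{c_n\ne1}}.
\end{equation}
Apart from the proof of \eqref{Y}, estimate \eqref{relax} was only used through
\begin{equation}\label{weak}
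|\av{yA}|\lesssim\eps(P+X+X^2)\quad\text{for }A=\cO(1),\ \Pi A=0 .
\end{equation}

Suppose first that $\av G>n$ at the point $(t,x)$. Then $\eps X\ge1$, so \eqref{relax} and \eqref{weak} are trivial. Since $\ell\lesssim\eps^{-1}\le X$, \eqref{err} is $O(\fa(\ell Y^2+PY))$.

Otherwise, $c_n\ne1$ only where $|v|^2+|v_*|^2\ge n$. The indicator of this set is $\cO(\eps^a)$ for every $a$, so \eqref{err} is admissible. For the same reason, \eqref{weak} follows from $\av{yA}=\frac14\dav{\dc y\,\dc\cL^{-1}A}$ and Lemma \ref{tame}. On this set we include all of $\dc y$ in the term $Z_2$ of Lemma \ref{gap}. By \eqref{tail}, its norm there is at most
$$C|y1_{|v|^2\ge n/2}|_m+Ce^{-n/16}X\lesssim n^{-1/2}(\fh+X/\eps)^{1/2}.$$
This gives the modified form of \eqref{relax}, which still implies \eqref{Y}.

\emph{The fields.} In $\bar D$, $\cK$, \eqref{res} and \eqref{zeq}, we apply $J$ to all fields. This changes $r$ by $\cO(\eps\fa)$. Since $J$ is a self-adjoint contraction of $L^2$, the integrated estimates are the same. The currents now leave $e\cdot(J\bar\jmath-j)$, which is admissible.

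\emph{The momentum.} The solution is regular, so the kinetic momentum balance holds. Testing its difference with that of $\bar G$ by $u$, we get the terms coming from $f$ and from the right side of \eqref{relmom}, together with
$$\mathcal I=\int u\cdot\big\{(\rho_\eps-\bar\rho)Je+(j_\eps-\bar\jmath)\times Jb\big\}dx .$$
By the Maxwell equations and Lemma \ref{ref}(5),
$$\mathcal I\simeq\int\big\{(\nabla\cdot e)\,J^{-1}(u\cdot Je)+(\nabla\times b-\dt e)\cdot J^{-1}(Jb\times u)\big\}dx .$$
Write $J^{-1}u_iJ=u_i+C_i$. By Leibniz's rule, $C_i$ is a sum of operators $n^{-2l}(\partial^au_i)\partial^{a'}J$ with $l\in\{1,2\}$ and $|a'|\le2l-1$. Hence $C_i$ and $\dt C_i$ have norm $O(1/n)$ on $L^2$, while $\nabla C_i$ and $C_i\nabla$ have norm $O(1)$. We use Poynting's identity for the terms with $u_i$, and $\dt b=-\nabla\times e$ for the terms with $C_i$. This gives
$$\mathcal I\simeq-\Dt\Big(\int u\cdot(e\times b)\,dx+\mathcal I_1\Big),\qquad|\mathcal I_1|\lesssim n^{-1}\|e\|_{L^2}\|b\|_{L^2}.$$
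So Lemma \ref{lin} holds with $\fp=0$, after adding $\mathcal I_1$ to $\mathcal F$. This does not affect the equivalence of $\Lambda$ and $\cM$.
\end{proof}

\subsection{Optimal convergence rate}

\begin{proof}[Proof of Theorem \ref{thm1}]
We compare $\cM$ with $\cH_\eps$. For positive $G_1,G_2$,
\begin{equation}\label{three}
h(G|G_1)=h(G|G_2)+h(G_2|G_1)+(G-G_2)\ln\frac{G_2}{G_1}.
\end{equation}
Let $\{G_1,G_2\}=\{\bar G,[1+\eps g]\}$, in either order. By Lemma \ref{ref}, $\ln(G_2/G_1)=\cO(\eps^2\fa)$, and $|\ln(G_2/G_1)|\lesssim1+\eps|u||v|$. Write $G-G_2=\eps\sqrt{G_2}\,y_2+\eps^2y_2^2/4$, where $y_2=2(w-\sqrt{G_2})/\eps$. We apply \eqref{tail} to $G_2$ with $R=1/\eps$, and get
$$\eps^{-2}\av{h(G|G_1)}\lesssim\eps^{-2}\av{h(G|G_2)}+\eps^2\fa^2 .$$
Hence $\cM(0)\lesssim\cH_\eps(0)+\eps^2$ and $\cH_\eps\lesssim\cM+\eps^2$. For renormalized solutions, the theorem follows from Lemma \ref{stab} and \eqref{rho}.

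For limit solutions we use Lemma \ref{trunc} and let $n\to\infty$. The functional $\cH_\eps$ is convex and weakly lower semicontinuous. Its initial values converge, because $\cH_\eps(0)-\cE(0)$ is affine in the data and $\ln[1+\eps g(0)]\in L^2\cap L^\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Here $g_1=\frac12V_0^2+\Psi[V_0]$, and
$$g_\eps=V+\eps g_1+\cO(\eps^2\fa)+y+(\bar w-1)y+\frac\eps4y^2 .$$
Since $V\in N$,
$${\rm dist}(g_\eps-\eps g_1,N)\lesssim|\Pi^\perp y|_m+\eps X+\eps Y^2+\eps^2\fa .$$
By Lemma \ref{stab}, the integrals of $P^2$ and $\fh$ over $(0,T)\times\R^3$ are $O(\eps^2)$. So \eqref{relax} and \eqref{Y} give \eqref{second}. By Lemma \ref{trunc}, the same holds for the truncated systems, and it passes to the limit by convexity.

The moment against $\sigma v\in N^\perp$ gives Ohm's law, since $\av{\sigma vg_\eps}=\eps j_\eps$ and $\av{\sigma vg_1}=j$. If $\Pi^\perp g_1\not\equiv0$, then \eqref{second} and $V_0\in N$ show that $\int_0^T\!\int_\Omega\av{|g_\eps-V_0|}\ge c\eps$ for some $\Omega$ and small $\eps$. This integral is at most $C\operatorname*{ess\,sup}(\sqrt{\cH_\eps}+\eps\cH_\eps)+C\eps^2$. The lower bound follows.
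\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(1) The condition $\sup|u|<1$ was only used to control $u\cdot(e\times b)$ and $u\cdot\fp$ in $\Lambda$. These terms now vanish.

(2) It suffices to treat renormalized solutions and the truncated systems. We enlarge $\fd$ so that \eqref{ent} is an equality. This preserves all the hypotheses, and $\cE+\fd$ is then nonincreasing. Let $n_0(t)=\|g(t)\|_{L^2}^2+\|(E,B)(t)\|_{L^2}^2$. By assumption and by \eqref{profile}, $n_0(t)\to0$ as $t\to\infty$, uniformly in $\eps$. Applying \eqref{three} to $1$ and $[1+\eps g]$, we get $\cE\le C_0(\cH_\eps+n_0)$ and $\cH_\eps\le C_0(\cE+n_0)$ with an absolute constant. Thus, for a.e.\ $t_0\in(T-1,T)$ and a.e.\ $t>T$,
$$\cH_\eps(t)\le C_0^2\big(\cH_\eps(t_0)+n_0(t_0)\big)+C_0\big(\fd(t_0)+n_0(t)\big).$$
By Theorem \ref{thm1} and Lemma \ref{stab}, $\cH_\eps+\fd\to0$ uniformly on $[0,T]$. We let $\eps\to0$ and then $T\to\infty$.
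\end{proof}

\end{document}
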